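# Connected Julia sets of Hénon maps with only saddle cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the complex Hénon maps $H_{c,a}(x,y)=(x^2+c+ay,\,ax)$, $a\neq0$. We prove that there are parameters for which the Julia set $J$ is connected and every periodic point is a saddle. These parameters accumulate on every boundary point of the Mandelbrot set. They fill sets of positive area on holomorphic curves through Feigenbaum polynomials whose Julia sets have positive area. The main step is a connectivity criterion which needs neither a dominated splitting nor an attracting or parabolic basin.

## 1. Introduction

We study the quadratic Hénon maps
$$H_{c,a}(x,y)=(x^2+c+ay,\ ax),\qquad a\neq 0,$$
whose Jacobian is $-a^2$. Let $K^\pm$ be the sets of points with bounded forward or backward orbit, and let $J=\partial K^+\cap\partial K^-$ be the Julia set. At $a=0$ the map degenerates to the polynomial $p(x)=x^2+c$.

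The Julia set of $p$ is connected when the critical point does not escape. The critical point may be held in an attracting or parabolic basin. It may also lie in the Julia set, as for $x^2+i$, and then all cycles can be repelling.

The known connectivity theorems for Hénon maps use the first mechanism. Hubbard and Oberste-Vorth [HOV] and Fornæss and Sibony [FS] treated perturbations of hyperbolic polynomials. Radu and Tanase [RT] proved that $J$ is connected for small semi-parabolic perturbations of a parabolic polynomial. These maps have a dominated splitting on $J$. Lyubich and Peters [LP2] showed that for $|a|<1/2$ a map with such a splitting is hyperbolic or has a semi-parabolic cycle. Outside this class, Yampolsky and Yang [YY] proved that $J$ is disconnected for a dense set of strongly dissipative golden-mean semi-Siegel maps. To our knowledge, every Hénon map known to have connected Julia set has an attracting or a neutral cycle.

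There is a reason for this. By Bedford and Smillie [BS], a dissipative map has connected Julia set exactly when none of its unstable critical points escapes. For small $a\ne0$, the critical point of $p$ is replaced by a Cantor set of critical points, one for each past. If no open basin holds them, keeping them all in $K^+$ looks like infinitely many conditions on two parameters. We show that these conditions can be met.

A set of parameters has *logarithmic density one* if its share of the annulus $r<|a|<a_0$, for the measure $|a|^{-2}\,d\mathrm{Area}$, tends to $1$ as $r\to0$. Such a set has positive area in every neighborhood of $0$.

**Theorem 1.1 (Main Theorem).** *There is a set of parameters $c_0$, accumulating on every boundary point of the Mandelbrot set, with the following property. There is a holomorphic function $c(a)$, $|a|<a_0$, with $c(0)=c_0$, such that for all $a$ in a set of logarithmic density one the Julia set of $H_{c(a),a}$ is connected and all its periodic points are saddles.*

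The proof has two parts, linked by the notion of an *admissible curve* (Definition 2.2). Along such a curve one critical orbit persists, together with a set $E$ of bounded orbits whose complement is very thin near the critical value. Nothing is assumed about the other critical points.

**Theorem 1.2 (Connectivity criterion).** *On an admissible curve, $J$ is connected for all $a$ in a set of logarithmic density one. Suppose moreover that all cycles of $x^2+c(0)$ are repelling and that no point of $E$ is preperiodic. Then this set can be chosen so that all periodic points are saddles.*

Avila and Lyubich [AL2] constructed a polynomial $p_*$ which is infinitely renormalizable with stationary primitive combinatorics, has a priori bounds, and has a Julia set of positive area.

**Theorem 1.3 (Admissible curves).** *Suppose that some renormalization of $x^2+c_0$ is hybrid equivalent to $p_*$. Then there is an admissible curve with $c(0)=c_0$ for which no point of $E$ is preperiodic.*

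Every small copy of the Mandelbrot set contains such a $c_0$, and small copies accumulate on the whole boundary [M2]. All cycles of $x^2+c_0$ are repelling. So Theorem 1.1 follows from Theorems 1.2 and 1.3.

The idea behind Theorem 1.2 is as follows. Suppose the past of a critical point follows the persistent critical orbit for $m$ steps. Its critical value then lies at distance about $|a|^{2m}$ from the persistent one, and it turns around that value $2m$ times as fast as $a$ turns around $0$. The set $E$ moves much more slowly. The critical values form a set of small dimension, so for most $a$ they all miss the thin complement of $E$.

The scheme of contracted directions, bound periods and parameter exclusion is due to Benedicks and Carleson [BC]. The different rates at which the stable and unstable geometries vary with the Jacobian also drive the instability found in [YY]. Here the excluded set is defined in advance, without induction, by one energy estimate for algebraic functions of $a$ (Section 4). The critical orbits are controlled in Section 5. In Section 6 we read connectivity on a transversal line, as in Dujardin [Du].

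Sections 7–9 prove Theorem 1.3. The thinness of the complement of $E$ is a strong form of McMullen's notion of a deep point [M1], and we derive it from [AL1]. The curve is obtained by a version of the Hénon renormalization of de Carvalho, Lyubich and Martens [CLM].

## 2. Preliminaries

Put $b=-a^2$. We write an orbit as $z_k=(x_k,ax_{k-1})$, and a tangent vector carried along it as $w_k=(u_k,au_{k-1})$. Then
$$x_{k+1}=x_k^2+c-bx_{k-1},\qquad u_{k+1}=2x_ku_k-bu_{k-1}.\tag{2.1}$$
Throughout, $|c|\le2.1$ and $a$ is small. Hence $\|DH\|\le10$ where $|x|\le9/2$. An orbit which starts with $|y|\le10|a|$ and reaches $|x_k|>5/2$ escapes, with $|x_k|$ increasing. We write $\partial_x=(1,0)$.

**Definition 2.1.** A set $E\subset\mathbb C$ is *thick* at $v\in E$ if, for some $0<\gamma<1$, the $(2-\gamma)$-dimensional Hausdorff content of $\mathbb D(v,\rho)\setminus E$ is $O(\rho^2)$.

**Definition 2.2.** Let $c(a)$ be holomorphic for $|a|<a_0$, with $c_0=c(0)$ in the Mandelbrot set. Put $H=H_{c(a),a}$. The curve is *admissible* if the following hold for some $A\ge1$.

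- **(A1)** There are a bounded orbit $(z_k^0)_{k\in\mathbb Z}$ and a tangent vector $(w^0_k)$ along it, with $x_k^0$ and $u^0_k$ holomorphic in $a$, such that $u_0^0=1$ and
$$|u_k^0|\le(A|b|)^k,\qquad (k+2)^{-A}\le|w^0_{-k}|\le(k+2)^A\qquad(k\ge0).$$
- **(A2)** There are a set $E$, thick at $c_0$, and a holomorphic motion $h_a$ of $E$ with $h_a(c_0)=v:=x_1^0$. Each point $z=(h_a(e),ax_0^0)$, $e\in E$, has a bounded forward orbit, and $|DH^k(z)\partial_x|\ge A^{-k}$ for all $k\ge0$.

In Sections 2–6 we fix an admissible curve. By (A1), $x^0_0=O(a^2)$. We use the two horizontal lines
$$L=\{y=10a\},\qquad L'=\{y=ax_0^0\},$$
parametrized by $x$. Let $P_n$ and $Q_n$ be the first coordinate of $H^n$ on $L$ and on $L'$. These are monic polynomials of degree $2^n$. We regard $E_a=h_a(E)$ as a subset of $L'$.

We may assume that $E$ is compact and that
$$\mathrm{Area}\{z\in\mathbb D(c_0,\rho):0<\operatorname{dist}(z,E)\le\tau\}\le C\rho^2\tau^\gamma\qquad(\rho>0,\ 0<\tau<1).\tag{2.2}$$
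Indeed, in each dyadic annulus of radius $\rho$ about $c_0$, cover the complement of $E$ by open disks with $\sum r^{2-\gamma}\le C\rho^2$. Replace $E$ by a small closed disk about $c_0$ with these disks removed. A removed disk of radius $r$ contributes at most $Cr\min(r,\tau)\le Cr^{2-\gamma}\tau^\gamma$ to (2.2).

We extend $h_a$ to $\mathbb C$ by Słodkowski's theorem. A dot denotes the derivative $a\,d/da$. For $z\ne z'$ in a bounded set, put $\Delta(a)=h_a(z)-h_a(z')$. Harnack's inequality for $\log(C/|\Delta|)$ gives
$$\log\frac C{|\Delta(a)|}=(1+O(|a|))\log\frac C{|\Delta(0)|},\qquad|\dot\Delta|\le C|a|\,|\Delta|\log\frac C{|\Delta|}.\tag{2.3}$$

We shall also use the following elementary fact. A polynomial $P$ has a root within distance
$$\deg P\cdot|P(x)/P^{(i)}(x)|^{1/i}\tag{2.4}$$
of any point $x$, for each $i\ge1$.

**Conventions for Sections 3–6.** Fix a large integer $N$ and let $\varepsilon\to0$. Put $\kappa=\varepsilon^{1/N}$ and $\tau_j=\varepsilon^{j/2}$. The parameter lies in
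$$\Omega_\varepsilon=\{\kappa\varepsilon<|a|<\varepsilon\},$$
which carries the probability measure proportional to $|a|^{-2}d\mathrm{Area}$. Constants $C$ may depend on the curve and on $N$, but not on $\varepsilon$. The letter $\eta$ denotes a positive number bounded by an absolute constant times $1/N$. Both may change from line to line. Thus $C^j$, and any absolute power of $\kappa^{-j}$, is at most $\varepsilon^{-\eta j}$.

## 3. Regular orbits and shadows

**Lemma 3.1.** *Let $0<\mu\le1$, $\Lambda=(100/\mu)^4$ and $|a|\le\Lambda^{-5}$. Let*
$$w_{k+1}=\begin{pmatrix}V_k&a\\a&0\end{pmatrix}w_k,\qquad |V_k|\le9,$$
*with $|w_0|=1$ and $|w_k|\ge\mu^k/8$ for $k\le n$.*

*(a) Let $w'_k$ solve the system with entries $V_k'$, and let $w_0'=w_0$. Suppose $|V'_k-V_k|\le\theta^{k+1}$ for $k<n$, where $|a|\le\theta\le\Lambda^{-2}$. Then for $k\le n$ we have $w_k'=\alpha_kw_k+r_k$ with $r_k\perp w_k$, $|\alpha_k-1|\le1/4$ and $|r_k|\le(\Lambda\theta)^k$.*

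*(b) Let $\phi$ be a linear form of norm one with $|\phi(w_n)|\ge\mu^n/8$. A solution $\hat w$ of the original system with $\phi(\hat w_n)=0$ satisfies $|\hat w_k|\le\Lambda^{k+1}|b|^k|\hat w_0|$ for $k\le n$.*

**Proof.** (a) We have $|w_{k+1}\wedge w'_{k+1}|\le|b||w_k\wedge w'_k|+10^{2k+1}\theta^{k+1}$. Hence $|w_k\wedge w_k'|\le(100\theta)^k$ and $|r_k|\le8(100\theta/\mu)^k$, with $r_0=0$. Now sum the inequalities
$$|\alpha_{k+1}-\alpha_k|\le8\mu^{-k-1}(10|r_k|+10^k\theta^{k+1}).$$

(b) Take $|\hat w_0|=1$ and write $\hat w_k=\alpha_kw_k+r_k$ orthogonally. The matrices have determinant $b$, so $|r_k|\le8(|b|/\mu)^k$. Also $|\alpha_n|\le8\mu^{-n}|r_n|$ and $|\alpha_{k+1}-\alpha_k|\le80\mu^{-k-1}|r_k|$. Summing backwards gives $|\alpha_k|\le2000\mu^{-1}(|b|/\mu^2)^k$. ∎

A point $z$ is *$\mu$-regular for $n$ steps* if $|x_k|\le4$ for $k\le n$ and some unit vector $w$ has images $|w_k|\ge\mu^k/2$ for $k\le n$. We say simply *regular* when $\mu=1/A$ and $w=\partial_x$.

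**Lemma 3.2 (Shadows).** *Let $\mu,\Lambda,a$ be as above. Let $z=(x,y)$ be $\mu$-regular for $n\ge1$ steps, and let $|y|,|y'|\le10|a|$. There is a point $z'$ at height $y'$ with*
$$|z_k'-z_k|\le2\Lambda^{k+1}|b|^k|y-y'|\qquad(k\le n).$$
*Moreover $|DH^k(z')\partial_x-\alpha_kw_k|\le(\Lambda^4|a|)^k$ for $1\le k\le n$, where $1/4\le|\alpha_k|\le\Lambda$.*

We call $z'$ an *$n$-step shadow* of $z$.

**Proof.** Let $\phi$ be the inner product with $w_n/|w_n|$, and follow the level curve of $\phi\circ H^n$ through $z$. Put $\theta=\Lambda^2|a|$. As long as $|z'_k-z_k|\le\theta^{k+1}/2$, Lemma 3.1(a) applies at $z'$. By (b), the unit tangent $\hat w$ of the level curve then satisfies $|\hat w_k|\le\Lambda^{k+1}|b|^k$.

The case $k=1$ shows that the first coordinate of $\hat w$ is at most $\Lambda^2|a|$. So the curve continues as a graph over $y$. Integration gives the stated bound, which is stronger than the one assumed. Hence the graph reaches the height $y'$.

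The first coordinate of $w$ is at least $\mu/30$. So $\partial_x=\alpha w+\alpha'\hat w$ with $1/2\le|\alpha|\le40/\mu$ and $|\alpha'|\le40/\mu$. The last assertion follows from (a) and (b). ∎

An *$L$-orbit of length $n$* is an orbit $z_0,\dots,z_n$ with $z_0\in L$ and $|x_k|\le4$. Its tangent vector is $w_k=DH^k\partial_x$, so that $u_k=P_k'(x_0)$. We shift the time index when convenient. A *center* of the orbit is a time $s\in[0,n]$ which maximizes $|w_s|\kappa^{-s}$. Thus, wherever the indices make sense,
$$|w_{s-k}|\le\kappa^{-k}|w_s|,\qquad|w_{s+k}|\le\kappa^k|w_s|.\tag{3.1}$$

**Lemma 3.3 (Forgetting the past).** *Let $s$ be a center and $1\le j\le s/2$. There is an $L$-orbit $z'$, starting at a time $r\in[s-2j,s-j]$, such that $|z_k'-z_k|\le\varepsilon^{(2-\eta)(k-r)}$ for $r\le k\le s$. Its tangent vector $w'_s$ makes an angle at most $\varepsilon^{(1-\eta)j}$ with $w_s$. Also $|w_s'|\ge\varepsilon^{\eta j}$ and*
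$$|w'_{s-k}|\le\varepsilon^{-k/2}|w'_s|.\tag{3.2}$$

**Proof.** We use Pliss' argument. Put $\mu=\kappa^4$, and let $r\in[s-2j,s]$ minimize $|w_r|\mu^{-r}$. If $r>s-j$, then
$$10^{-j}|w_s|\le|w_r|\le\mu^j|w_{s-2j}|\le\kappa^{2j}|w_s|,$$
which is false. By minimality, $z_r$ is $\mu$-regular for $s-r$ steps. Take its shadow on $L$. Since $\Lambda\le\varepsilon^{-\eta}$, the assertions follow from Lemma 3.2 and (3.1). ∎

Suppose that $z_{s+1}$ is regular up to time $n$. Then at one of the times $n'\in\{n-1,n\}$ with $n'>s$,
$$|\partial x_{n'}/\partial x_{s+1}|\ge A^{-(n'-s-1)}/4.\tag{3.3}$$

**Lemma 3.4 (Nondegeneracy).** *Let an $L$-orbit of length $n$ satisfy (3.2) at a time $s<n$. Suppose that $z_{s+1}$ is regular up to time $n$, and that $g=\partial x_n/\partial x_{s+1}$ satisfies $|g|\ge A^{-(n-s-1)}/8$. Then at the initial point*
$$|P_n''|\ge|g||u_s|^2-C^n|P_n'|/|u_s|.$$

**Proof.** Put $g_k=\partial x_n/\partial x_k$ and $g_{n+1}=0$. Then
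$$P_n'=g_su_s-bg_{s+1}u_{s-1},\qquad P_n''=2\sum_{k<n}u_k^2g_{k+1}.$$
The sequence $\hat u_k=u_sb^{k-s}g_{k+1}/g$ solves the linear equation in (2.1). It satisfies $\hat u_s=u_s$, $\hat u_n=0$ and $\hat u_{s-1}-u_{s-1}=P_n'/(bg)$. Hence
$$|\hat u_k-u_k|\le(10/|b|)^{s-k}|P'_n/g|\quad(k<s),\qquad|\hat u_k-u_k|\le10^{k-s}|P'_n/g|\quad(k>s).$$
It follows that
$$P_n''=\frac{2g}{u_s}\Big(u_s^3+\sum_{k<s}b^{s-k}u_k^3+\sum_{s<k<n}b^{s-k}\hat u_k^3\Big)+O\big(C^n|P_n'|/|u_s|\big).$$
By (3.2), $|u_k|\le2\varepsilon^{-(s-k)/2}|u_s|$ for $k<s$. By Lemma 3.1(b), $|\hat u_k|\le(C|b|)^{k-s}|u_s|$ for $k>s$. So both sums are $O(\varepsilon^{1/2}|u_s|^3)$. ∎

## 4. Parameter exclusion

A *multifunction* is the set of roots of a monic polynomial whose coefficients are bounded holomorphic functions on $|a|<a_0$. We shrink $a_0$ once, so that the bounds of Section 2 hold on this disk. Off a discrete set each root $w$ is locally holomorphic, so $\dot w$ is defined. Finite unions of multifunctions are multifunctions, and so are their linear combinations with bounded holomorphic coefficients.

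**Lemma 4.1 (Energy estimate).** *Suppose that a multifunction has degree $D$ and roots bounded by $e^S$, where $S\ge0$. For $\omega\ge1$, the mean over $\Omega_\varepsilon$ of*
$$\sum_w\frac{|\dot w|^2}{(|w|+\varepsilon^\omega)^2}$$
*is at most $CD(S+\omega)^2$.*

**Proof.** Put $\tau=\varepsilon^\omega$ and $\psi(w)=(1+\log(1+|w|^2/\tau^2))^2$. A computation shows that the Laplacian of $\psi$ is at least $8/(|w|^2+\tau^2)$. The function $U(a)=\sum_w\psi(w)$ is subharmonic, and
$$0\le U\le CD(S+\omega)^2\log^2(1/\varepsilon).$$
By Jensen's formula, the Laplacian of $U$ has mass at most $C\sup U/\log(1/\varepsilon)$ in $|a|<\varepsilon$. Divide by the logarithmic area of $\Omega_\varepsilon$, which is $(2\pi/N)\log(1/\varepsilon)$. ∎

We apply this to three families.

*Approximate critical values.* Let $Z_j$ consist of all $\xi$ such that $Q_n(\xi)$ is a critical value of $P_{n'}$, for some $n,n'\le(N+2)j$. Here $D,S\le C^j$.

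*Slices.* Let $1\le\ell\le m/10$ and $k=m-\ell$. Consider the $L$-orbits $\tilde x$ which start at a time in $[-k-200\ell,-k]$ and satisfy $\tilde x_n=x_n^0$ for $n=-k+4\ell-1$ or $n=-k+4\ell$. Let $X_{m,\ell}$ consist of the numbers
$$u^0_{-k-1}(\tilde x_{-k}-x^0_{-k})-u^0_{-k}(\tilde x_{-k-1}-x^0_{-k-1}).$$
Here $D\le C^\ell$ and $S\le C\log m$.

*Nets in the gaps of $E$.* Let $j\ge2$ and $\tau=\tau_j$, and let $\rho\in[\tau/2,1]$ be dyadic. Let $G_{j,\rho}$ be a maximal $\tau^{1+\gamma/100}$-separated subset of
$$\{z:\ |z-c_0|\le\rho\tau^{-\gamma/100},\quad\tau^{1+\gamma/100}\le\operatorname{dist}(z,E)\le\tau^{1/3}\}.\tag{4.1}$$
By (2.2) it has at most $C\rho^2\tau^{\gamma/4+\gamma/25-2}$ points.

Fix a large constant $C_1$. Given $B\ge1$, call $a\in\Omega_\varepsilon$ *good* if all the derivatives below are defined and the following inequalities hold.

- **(G1)** $|\dot w|\le BC_1^j(|w|+\varepsilon^j)$ for $w\in Z_j-Z_{j-1}$, and for $w\in Z_j-v-b^{m-\ell+1}X_{m,\ell}$ with $m\le j$.
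- **(G2)** $|\dot w|\le Bm^{3/4}C_1^\ell(|w|+\varepsilon^{10\ell})$ for $w\in X_{m,\ell}$, and for $w\in X_{m,\ell}-bX_{m,\ell-1}$.
- **(G3)** $|\dot w|\le B\rho\,\tau_j^{\gamma/8-1}(|w|+\tau_j)$ for $w\in Z_j-h_a(G_{j,\rho})$.

Each condition has the form $|\dot w|\le BT(|w|+\varepsilon^\omega)$. The sum of $D(S+\omega)^2/T^2$ over all the conditions is bounded independently of $\varepsilon$. By Lemma 4.1 and Chebyshev's inequality,
$$\mathrm{Prob}\,(a\text{ is not good})\le C/B^2.\tag{4.2}$$
From now on $B$ is fixed, $\varepsilon$ is small in terms of $B$, and $a$ is good.

**Lemma 4.2 (Fast roots avoid the gaps).** *Fix $\sigma>0$ and let $\varepsilon$ be small. Let $j\ge2$, $\xi\in Z_j$ and $\rho=|\xi-v|$. Suppose that*
$$\tfrac12\tau_j\le\rho\le\varepsilon^{1/3},\qquad\operatorname{dist}(\xi,E_a)\le2\tau_{j-1},\qquad|\dot\xi-\dot v|\ge\sigma\rho\,\frac{\log(1/\rho)}{\log(1/\varepsilon)}.$$
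*Then $\operatorname{dist}(\xi,E_a)\le\tau_j/2$.*

**Proof.** Otherwise (2.3) shows that $h_a^{-1}(\xi)$ lies in the set (4.1) for a dyadic $\rho'\in[\rho,2\rho]$. So $|\xi-h_a(z)|\le\tau_j/4$ for some $z\in G_{j,\rho'}$. By (G3) and (2.3),
$$|\dot\xi-\dot v|\le CB\rho\,\tau_j^{\gamma/8}+C\varepsilon\rho\log(1/\rho).$$
This contradicts the last hypothesis. ∎

## 5. Control of the critical orbits

**Theorem 5.1.** *Let an $L$-orbit of length $n$ have a center $s<n$. Then $z_{s+1}$ is regular for $n-s+N$ steps, and $|x_k|\le3$ during these steps. For $1\le j\le(n-s)/N$, its $Nj$-step shadow $\zeta_j$ on $L'$ satisfies*
$$\operatorname{dist}(\zeta_j,E_a)\le\tau_j.\tag{$S_j$}$$

**Proof.** We use induction on $n$ and, for a fixed orbit, induction on $j$.

By (3.1), $w_s$ is almost horizontal and $|x_s|\le\kappa$. So $z_{s+1}$ is within $C\kappa^2$ of $z_1^0$. It is therefore regular for $3N$ steps, with $|x_k|\le 3$. This settles the case $n-s<N$.

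If $n-s\ge N$, then $|w_{s+N}|\le\varepsilon|w_s|$, while $w_{s+1}=2x_su_s\partial_x+O(\varepsilon|u_s|)$. Hence
$$|x_s|\le C\varepsilon,\tag{5.1}$$
and $(S_1)$ follows.

Suppose that $(S_j)$ holds. For $k\le3Nj$, the $k$-th iterate of $z_{s+1}$ is then within $\theta^{k+1}/2$ of the $k$-th iterate of one point of $E_a$, where $\theta=\kappa^{1/8}$. By (A2) and Lemma 3.1(a),
$$|DH^k(z_{s+1})\partial_x|\ge\tfrac34A^{-k},\qquad|x_{s+1+k}|\le3\qquad(k\le3Nj).$$
So it remains to deduce $(S_j)$ from $(S_{j-1})$, for $2\le j\le(n-s)/N$. The last display shows that $\zeta_1,\dots,\zeta_j$ are defined. The next three lemmas are part of the proof.

**Lemma 5.2 (Step 1: approximation).** *For each $i\le j$ there is $\xi_i\in Z_i$ with $|\xi_i-\zeta_i|\le\varepsilon^{(1-\eta)i}$. For $i\ge2$,*
$$|\zeta_i-\zeta_{i-1}|\le\varepsilon^i,\qquad|\dot\xi_i-\dot\xi_{i-1}|\le\varepsilon^{(1-\eta)(i-1)}.$$

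**Proof.** Let $z'$ be given by Lemma 3.3 with depth $i$, or let $z'=z$ if $s<2i$. Choose $n'\in\{s+Ni-1,\,s+Ni\}$ satisfying (3.3). By Lemma 3.1(a) with $\theta=\kappa$, the points $z'_{s+1}$ and $\zeta_i$ are regular and satisfy (3.3) with $8$ in place of $4$.

Let $P$ be the polynomial which gives $x'_{n'}$ in terms of the initial point of $z'$. By (3.1) and the angle estimate, $|P'|\le\varepsilon^{(1-\eta)i}$ at that point. By Lemma 3.4, $|P''|\ge\varepsilon^{\eta i}$. So (2.4) gives a critical point of $P$ within $\varepsilon^{(1-\eta)i}$. Its critical value is within $\varepsilon^{(1-\eta)i}$ of $x_{n'}$, and hence of $Q_{n'-s-1}(\zeta_i)$. Since $|Q'_{n'-s-1}(\zeta_i)|\ge C^{-i}$, a second use of (2.4) gives $\xi_i$.

The difference of the orbits of $\zeta_i$ and $\zeta_{i-1}$ solves the linear system whose entry $V'_k$ is the sum of their first coordinates. It starts horizontally. By Lemma 3.1(a), it shrinks by at most a factor $C^i$ in $N(i-1)$ steps. At that time it is at most $C^i|b|^{N(i-1)}$, by Lemma 3.2. This gives the first inequality. The second follows from (G1). ∎

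**Lemma 5.3 (Step 2: slices).** *Let an $L$-orbit have length $n_1$ with $5\ell\le n_1<n$, and let $|x_{n_1}|\le3$. For $k=n_1-1$ and $k=n_1$, let $x_k^*$ be a number with $|x_k^*-x_k|\le\varepsilon^{9\ell}$. Then for one of these two values of $k$ there is an $L$-orbit $\tilde x$, starting at a time in $[n_1-200\ell,\,n_1-5\ell]$, with $\tilde x_k=x_k^*$. It satisfies $|\tilde x_t-x_t|\le\varepsilon^{4\ell}$ for $n_1-5\ell\le t\le k$.*

**Proof.** First we shorten the orbit. Consider any $L$-orbit of length $n_2\in[200,n)$, with center $s_2$. If $s_2+1\le n_2/2$, replace it by the orbit of the shadow of $z_{s_2+1}$ on $L$. This shadow exists by the induction hypothesis. Otherwise apply Lemma 3.3 with depth $\lfloor n_2/8\rfloor$, and continue the new orbit up to the old final time.

In both cases the new length lies in $[n_2/9,\,n_2-1]$, and the last $n_2/16$ points move by at most $\varepsilon^{n_2/10}$. Repeat until the length is less than $200\ell$. In total, the points at times $t\ge n_1-5\ell$ move by at most $2\varepsilon^{20\ell}$.

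If the final time is a center of the resulting orbit, the corresponding polynomial $P$ has $|P'|\ge\varepsilon^{\eta\ell}$. Otherwise use the induction hypothesis, (3.3) and Lemma 3.4. They give $\max(|P'|,|P''|)\ge\varepsilon^{\eta\ell}$ for one of the last two times $k$. By (2.4), $P-x_k^*$ has a root within $\varepsilon^{(9/2-\eta)\ell}$ of the initial point. The orbit of this root is $\tilde x$. ∎

**Lemma 5.4 (Step 3: transversality).** *There is $\sigma>0$, independent of $\varepsilon$ and of the orbit, with the following property. If $2\le i\le j$ and $\rho=|\zeta_i-v|$ satisfies $\tau_i<\rho\le2\tau_{i-1}$, then $|\dot\xi_i-\dot v|\ge\sigma i\rho$.*

**Proof.** Suppose first that $i$ is below a bound $i_0$ independent of $\varepsilon$. Then $w=\xi_i-v$ is a small nonzero root of one of finitely many fixed multifunctions. It is given by a Puiseux series vanishing at $a=0$. So $\dot w/w$ is close to one of finitely many positive rational numbers. We may therefore assume that $i$ is large in terms of $B$.

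Shift time so that $s=0$, normalize $u_0=1$, and put $d_k=x_k-x_k^0$. Consider the Wronskians
$$F_k=b^{1-k}(u^0_{k-1}d_k-u^0_kd_{k-1}),\qquad W_k=b^{1-k}(u^0_{k-1}u_k-u^0_ku_{k-1}).$$
By (2.1),
$$F_{k+1}-F_k=b^{-k}u_k^0d_k^2,\qquad W_{k+1}-W_k=2b^{-k}u_k^0u_kd_k.\tag{5.2}$$

*The future.* The heights of $z_1$ and $\zeta_i$ differ by $ad_0$. So Lemma 3.2 gives
$$|d_k|\le C^k(\varepsilon^k|d_0|+\rho)\qquad(1\le k\le Ni).\tag{5.3}$$
For the orbit of $\zeta_i$, the quantity $F_1$ equals $\zeta_i-v$. At time $Ni+1$, the values of $F$ for the two orbits differ by at most $\varepsilon^{Ni}$. Summing (5.2) along both orbits and using (A1), we get
$$\zeta_i-v=F_0+O(|d_0|^2+C^i\rho^2).\tag{5.4}$$

*The past.* Put $\Theta=|F_0|+|d_0|^2$. By (5.1) and (5.4), $0<\Theta\le C\varepsilon^2$. Let $A'=3A+10$. Let $m$ be the largest integer such that $\Theta|b|^{-k}\le(k+2)^{-4A'}$ for all $0\le k\le m$. We claim that for $0\le k\le m$,
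$$|d_{-k}|\le(k+2)^{A'}t_k,\qquad\text{where }t_k=|d_0|+\Theta|b|^{-k},\tag{5.5}$$
$$|F_{-k}-F_0|\le C|b||d_0|^2+3(k+2)^{3A'}\Theta^2|b|^{-k}.\tag{5.6}$$

Suppose that (5.5) holds up to $k$. Then (5.2) gives (5.6). It follows that $|F_{-l}|\le2\Theta$ and $|d_{-l}|^2\le2t_l$ for $l\le k$. Write $z_l-z_l^0=\alpha_lw_l^0+r_l$ orthogonally. Then
$$|r_l|=\frac{|b^lF_l|}{|a||w_l^0|},\qquad|\alpha_{l+1}-\alpha_l|\le\frac{10|r_l|+|d_l|^2}{|w^0_{l+1}|},\qquad|\alpha_0|\le|d_0|+|r_0|.$$
Hence $|\alpha_{-k}|\le30(k+2)^{2A+1}t_{k+1}$. Since $|d_{-k-1}|\le|\alpha_{-k}||u^0_{-k-1}|+|r_{-k}|/|a|$, we obtain (5.5) for $k+1$. This proves the claim.

In particular $|d_{-k}|<1$ for $k\le m$. The term which precedes the initial point of an $L$-orbit equals $10$. So our orbit starts no later than time $-m$, and the computation stays within its range.

*The tangency.* Sum the second identity in (5.2) over $-m\le k<Ni$. The term $k=0$ is $2d_0$. By (3.1) and (A1), $|W_{Ni}|\le\rho$. By the maximality of $m$, $|W_{-m}|\le\Theta\varepsilon^{-\eta(m+1)}$. By (5.3) and (5.5), the terms with $k\ne0$ add up to at most
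$$\tfrac12(|d_0|+\rho)+\Theta\varepsilon^{-\eta(m+1)}.$$
Since $\Theta\le\min(|b|^m,C\varepsilon^2)$, we get $|d_0|\le\Theta^{0.9}+2\rho$. By (5.4), $\Theta\le2\rho+C|d_0|^2$. Therefore
$$|d_0|\le C\rho^{0.9},\qquad F_0=\zeta_i-v+O(\rho^{1.7}),\qquad\tfrac12\rho\le\Theta\le2\rho.\tag{5.7}$$
Thus $i/5\le m\le i$ and $\rho\ge\frac12|b|^{m+1}(m+3)^{-4A'}$.

*The velocity.* Put $\ell_1=\lfloor m/10\rfloor$ and $\ell_0=\lceil C+C\log m/\log(1/\varepsilon)\rceil$. Take $C$ so large that $\varepsilon^{-3}$ and all the powers of $m$ above are at most $\varepsilon^{-\eta\ell_0}$. Since $m$ is large, $\ell_0\le\ell_1$.

Let $\ell_0\le\ell\le\ell_1$. By (5.5) and (5.7), $|d_t|\le\varepsilon^{9\ell}$ at the times $t=-m+5\ell-1$ and $t=-m+5\ell$. Apply Lemma 5.3 to our orbit stopped at time $-m+5\ell$, with $x_t^*=x_t^0$. Together with (5.6) for $k=m-\ell$ and (5.7), it gives $X_\ell\in X_{m,\ell}$ such that
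$$Y_\ell:=b^{m-\ell+1}X_\ell=(\zeta_i-v)(1+O(\varepsilon^\ell)),\qquad|X_\ell|\ge\varepsilon^{3\ell}.$$
We have $\dot b=2b$ and $C_1^{\ell_0}\le Cm^{1/8}$. So (G2) gives
$$\dot Y_{\ell_0}/Y_{\ell_0}=2(m-\ell_0+1)+O(Bm^{7/8}),\qquad|\dot Y_\ell-\dot Y_{\ell-1}|\le CBm\,C_1^\ell\varepsilon^{\ell-1}\rho.$$
For large $m$ it follows that $|\dot Y_{\ell_1}|\ge\frac32m\rho$.

Finally, $w=\xi_i-v-Y_{\ell_1}$ satisfies $|w|\le C\varepsilon^{\ell_1}\rho$. By (G1), $|\dot w|\le\rho$. Hence $|\dot\xi_i-\dot v|\ge m\rho\ge i\rho/5$. ∎

We can now prove $(S_j)$. It holds if $|\zeta_j-v|\le\tau_j$, because $v\in E_a$. Otherwise let $i\le j$ be the first index with $\rho:=|\zeta_i-v|>\tau_i$. Then $i\ge2$ and $\rho\le2\tau_{i-1}$. By Lemma 5.2, both $|\xi_j-\zeta_i|$ and $|\dot\xi_j-\dot\xi_i|$ are at most $\varepsilon^{(1-\eta)i}$, which is much smaller than $\sigma\rho$.

By Lemma 5.4 and $(S_{j-1})$, the point $\xi_j$ satisfies the hypotheses of Lemma 4.2. Thus $\operatorname{dist}(\xi_j,E_a)\le\tau_j/2$, and $(S_j)$ follows. This completes the proof of Theorem 5.1. ∎

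## 6. Connectivity and periodic points

**Proposition 6.1.** *If $a$ is good, then $K^+\cap L$ and $J$ are connected.*

**Proof.** We first show that every critical value of $P_n$ has modulus at most $3$. Take an orbit from $L$ with $|x_n|>3$, and let $n_1$ be the first time with $|x_{n_1}|>3$.

Suppose that $n_1\ge1$. By Theorem 5.1, the orbit of length $n_1-1$ has its center at its final time. So $w_{n_1-1}$ is almost horizontal. Since $|x_{n_1-1}|\ge1/2$, we get $|u_{n_1}|\ge|u_{n_1-1}|/2>0$. In all cases $|x_k|>3$ for $k\ge n_1$, and by (2.1) $|u_k|$ increases from then on. Thus $P_n'\neq0$ at the initial point.

The compact sets $\{|P_n|\le3\}$ are therefore connected. They decrease to $K^+\cap L$, which is connected as well.

A repelling cycle of $x^2+c_0$ continues to a saddle whose local stable manifold crosses $L$ transversally. Let $W^u\simeq\mathbb C$ be its unstable manifold. By [BS], it suffices to show that the components of $W^u\setminus K^+$ are simply connected.

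If they are not, some Jordan disk in $W^u$ meets $K^+$ while its boundary does not. The Green function $G^+$ is positive on the boundary and is not harmonic inside. By the inclination lemma, forward images of arbitrarily small disks in $L$ converge to this disk. Those small disks then meet $K^+$, while their boundaries do not. This is impossible, since $K^+\cap L$ is connected and is not a point. ∎

**Proof of Theorem 1.2.** Since $B$ is arbitrary, (4.2) and Proposition 6.1 give the first assertion.

Assume now the additional hypotheses. The points of a given period form a finite branched cover of the disk $|a|<a_0$. Over $a=0$, one eigenvalue is $0$ and the other has modulus greater than $1$. So on no component of the cover is an eigenvalue, or the ratio of the eigenvalues, a constant of modulus $1$. Hence for almost every $a$, no cycle has an eigenvalue of modulus $1$ or two eigenvalues of equal modulus.

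Suppose that such a good parameter has a sink. We use [DL, Theorem A.1]: if $|b|<1/4$ and the eigenvalues of a sink have distinct moduli, then the unstable manifold of any saddle is tangent somewhere to the strong stable foliation of the basin. The tangency is isolated, since otherwise that unstable manifold would be a strong stable leaf and hence bounded. By the inclination lemma and Hurwitz's theorem, some $H^n(L)$ also has a tangency.

This gives an infinite $L$-orbit which converges to the sink and has $|w_k|=O(\varepsilon^k)$. One time $s$ is a center for all large lengths. By Theorem 5.1 and Lemma 5.2, the shadows $\zeta_j$ converge to a point $h_a(e)\in E_a$. By Lemma 3.2 the orbit of this point also converges to the sink.

The same then holds for nearby parameters. Let $n$ be the period of the sink. Along the orbit of $h_a(e)$, the functions $x_{k+n}-x_k$ are uniformly bounded and holomorphic in $a$, and they tend to $0$ on an open set. By Vitali's theorem they tend to $0$ at $a=0$. So the orbit of $e$ under $x^2+c_0$ converges to a repelling cycle, and $e$ is preperiodic. This is a contradiction. Since $|b|<1$, all cycles are saddles. ∎

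## 7. A thick subset of a Feigenbaum Julia set

Let $p(x)=x^2+c_0$ be as in Theorem 1.3, with postcritical set $\mathcal P$. The conventions on $\varepsilon$ and $N$ are no longer in force. Constants now depend only on $p$.

We use the standard geometry of such maps [M1], [AL1, §2]. There are pre-renormalizations
$$f_n=p^{q_n}:U_n\to V_n,\qquad q_n=q_0q^n,$$
with Julia sets $J_n\ni0$ and the following properties.

- After rescaling, the $f_n$ converge exponentially to a fixed point $g_*$ of renormalization.
- The disks $U_n$, $V_n$ and the annuli between them have bounded geometry, and $\operatorname{diam}V_n\asymp\operatorname{diam}J_n\asymp\lambda^n$ for some $\lambda<1$.
- $V_{n+1}\Subset U_n$ and $\mathcal P\cap V_n\subset J_n$.
- The $q_n$ images of $J_n$ are disjoint, and $p$ is a homeomorphism of $\mathcal P$.
- The $f_n$ are uniformly quasiconformally conjugate to $p_*$, so $\mathrm{Area}(J_n)\asymp\lambda^{2n}$.

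We may start at a deep level and replace $q$ by a power. In particular $q\ge3$.

**Proposition 7.1.** *There are a constant $M$ and a set $E\subset p(J_0)$, thick at $c_0$, with the following property. For $e\in E$ and $n\ge1$, the first time $k_n$ with $p^{k_n}(e)\in J_n$ is at most $M^n$, and*
$$M^{-n}\le|Dp^k(e)|\le M^n\qquad(0\le k\le k_n+q_n).$$

**Proof.** The map $p^{q_0-1}$ is conformal near $c_0$. So it suffices to prove the analogous statement for $f=f_0$ at its critical value $\hat v=f(0)$. In this proof, times refer to $f$.

*Copies.* Suppose that $f^k(z)\in U_n$ and that the pullback of $V_n$ along the orbit is not univalent. Since $\mathcal P\cap V_n\subset J_n$, its component at time $k-q^n$ is $U_n$. So the pullback is univalent at the first visit to $U_n$, and also at the first visit to $J_n$. By Koebe's theorem,
$$|Df^k(z)|\ge\lambda^n/C\quad\text{at the first visit to }U_n.\tag{7.1}$$

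A *copy* $X$ of $J_n$ is a pullback of $J_n$ along a first visit. Let $\hat X$ be the corresponding pullback of $U_n$. It has bounded distortion, and it meets $\mathcal P$ only in $X$. Distinct copies of $J_n$ are disjoint. Each is surrounded by $n$ nested annuli of definite modulus. Hence $\operatorname{diam}X\le C\theta^n$ for some $\theta<1$.

*The Poincaré measure.* By [AL1, Theorems C and D], a Feigenbaum map with stationary combinatorics and a Julia set of positive area has Poincaré exponent less than $2$. Choose $z_*\in V_0\setminus\overline{U_0}$. Then for some $s\in(1,2)$ the measure
$$\nu=\sum_{k\ge0}\ \sum_{f^k(z)=z_*}|Df^k(z)|^{-s}\delta_z$$
is finite. We have $\nu(\hat X)\asymp(\operatorname{diam}X/\lambda^n)^s\,\nu(U_n)$. A bounded iterate of $f_n$ maps part of $U_{n+1}$ onto $U_n$ with bounded derivative. So $\nu(U_n)\ge C^{-n}$ for $n\ge1$, and
$$\nu(\hat X)\ge C^{-n}(\operatorname{diam}X)^s.\tag{7.2}$$

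We use the following consequence of the Vitali covering lemma. Suppose that sets $Y$ have diameter at most $r$ and satisfy $\nu(Y)\ge\delta(\operatorname{diam}Y)^s$. Then for $t\ge s$ their union has $t$-dimensional content at most
$$C\delta^{-1}r^{t-s}\,\nu\Big(\bigcup Y\Big).\tag{7.3}$$

A point of $J_0$ which never lands in $J_n$ is infinitely often at a definite distance from $\mathcal P$. The pullbacks of disks of definite size at those times shrink to the point, and they satisfy the hypothesis of (7.3). So such points form a set of zero $t$-content for every $t>s$. In particular, the copies of $J_n$ cover almost all of $J_0$.

Since $J_0$ has positive area, there are disjoint sets $\hat X$ with $\sum(\operatorname{diam}X)^2\ge1/C$. For them, $\sum(\operatorname{diam}X)^s\ge\theta^{-(2-s)n}/C$. As $\nu$ is finite, $\nu(U_n)\le C\theta^{(2-s)n}\lambda^{sn}$. Pulling this back to the copy $f(J_n)$, we find $\alpha>0$ such that
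$$\nu(\mathbb D(0,r))+\nu(\mathbb D(\hat v,r))\le Cr^{s+\alpha}.\tag{7.4}$$

*Thickness.* Let $E$ consist of the points $z\in J_0$ such that, for every $n\ge1$:

1. $z$ lies in a copy of $J_n$ of diameter at least $M^{-n}$;
2. the landing point of $z$ in $J_n$ has modulus at least $M^{-10n}$.

For large $M$ we have $\hat v\in E$. Fix $t\in(s,2)$ with $t+\alpha/2\ge2$. We estimate the $t$-content of $\mathbb D(\hat v,\rho)\setminus E$.

Cover the closure of $U_0\setminus f^{-1}(U_0)$ by finitely many Jordan domains which contain $z_*$ and are compactly contained in $V_0\setminus J_0$. Their pullbacks cover the escaping points near $\hat v$ and have bounded distortion. Those which meet $\mathbb D(\hat v,\rho)$ lie in $\mathbb D(\hat v,C\rho)$. By (7.3) and (7.4), the escaping points contribute at most $C\rho^{t+\alpha}$.

Let $n\le\delta\log(1/\rho)$, where $\delta>0$ is small. The points of $f(J_n)\cap\mathbb D(\hat v,\rho)$ satisfy both conditions. For any other copy $X$ which meets this disk, $\hat v\notin\hat X$, so $\hat X\subset\mathbb D(\hat v,C\rho)$. By (7.2)–(7.4), these copies contribute at most $C^n\rho^{t+\alpha}$. The sum over this range of $n$ is $O(\rho^2)$.

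Let $n>\delta\log(1/\rho)$. The copies which violate condition 1 contribute at most $C^nM^{-(t-s)n}$. By area, there are at most $CM^{2n}$ other copies. In each of them, condition 2 removes a set of diameter at most $CM^{-9n}$. For large $M$, the sum over this range of $n$ is also $O(\rho^2)$. So $E$ is thick.

*Derivatives.* An orbit segment of length at most $q^m$ in the cycle of $J_m$ splits into at most $2qm$ returns $f_0,\dots,f_m$. Each return has bounded derivative. So the derivative along the segment is at most $C^m$. The same holds for segments which start within $C_2^{-m}$ of the cycle, if $C_2$ is large.

We claim that
$$|Df^k(z)|\ge C^{-m}\quad\text{if }z,\dots,f^{k-1}(z)\in J_0\setminus U_m.\tag{7.5}$$
If $\operatorname{dist}(f^k(z),\mathcal P)\ge C_2^{-m}$, this is Koebe's theorem. Otherwise the orbit makes its first visit to $U_m$ within $q^m$ further steps. The claim then follows from (7.1) and the upper bound just proved.

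Let $e\in E$ lie in the copy $X$ of $J_n$. Suppose that its orbit first visits $U_m$ at a time $k<k_n$, and put $X'=f^k(X)$. Since $0\notin\hat X'$, we have $\hat X'\subset\mathbb D(0,C\lambda^m)$. By (7.2) and (7.4), $\operatorname{diam}X'\le C^n\lambda^{m(1+\alpha/s)}$. By (7.1), $\operatorname{diam}X\le C^n\lambda^{m\alpha/s}$. So condition 1 forces $m\le Cn$.

Together with condition 2, this shows that the orbit avoids some $U_m$ with $m\le Cn$ at all times before $k_n+q^n$. By (7.5), every segment of this part of the orbit has derivative at least $C^{-n}$. Since $|Df^{k_n}(e)|\asymp\lambda^n/\operatorname{diam}X$, we get $|Df^k(e)|\le C^n$ for $k\le k_n$. The next $q^n$ steps lie in the cycle of $J_n$ and cost another factor $C^n$.

Finally, the copies $f^k(X)$, $k<k_n$, are disjoint and have area at least $C^{-n}$. Hence $k_n\le C^n$. The proposition follows, with a larger constant in place of $M$. ∎

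No point of $E$ is preperiodic, since its orbit enters every $J_n$. We may take $E$ of small diameter.

## 8. Construction of the curve

We use the following results of Lyubich [L, §§4–6]. They apply to complex stationary combinatorics with a priori bounds; see [L, §1.5].

After increasing $q$, the renormalization operator $\mathcal R$ is holomorphic near $g_*:U\to V$ in a Banach space of normalized holomorphic maps on $U$. The hybrid class of $g_*$ is there a smooth hypersurface $\{T=0\}$. It is $\mathcal R$-invariant, and on it $\mathcal R$ at least halves the distance to $g_*$. The operator is transversally nonsingular, so $T\circ\mathcal R=\chi T$ with $\chi$ holomorphic and nonvanishing. After increasing $q_0$, the normalized $q_0$-th iterate of $x^2+c$ is close to $g_*$, and it crosses the hypersurface transversally at $c=c_0$.

Let $\beta>0$ be very small, and put $\beta_n=\beta^{q_n}$. Constants $C$ do not depend on $\beta$. So any fixed power of $\beta_n$ absorbs the factors $C^{n+1}$ and $10^{Cq_{n+1}}$.

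**Proposition 8.1.** *There are $a_0>0$ and a holomorphic function $c(a)$, $|a|<a_0$, with $c(0)=c_0$. For each $n$ there are a map $g_n$ on a disk $U_n(a)$ and a function $\gamma_n$ on a larger disk, both holomorphic in $a$, with the following properties.*

*(a) The map $g_n$ is affinely conjugate to a map near $g_*$ in its hybrid class. It equals $f_n$ when $a=0$.*

*(b) If $x\in U_n(a)$ and $|y-\gamma_n(x)|\le\beta_n$, then $(x',y')=H^{q_n}(x,y)$ satisfies*
$$|x'-g_n(x)|\le2\cdot10^{q_n}\beta_n,\qquad|y'-\gamma_n(x')|\le\beta_n^2.$$

*(c) On $U_{n+1}(a)$ we have $|g_{n+1}-g_n^q|\le\beta_n$ and $|\gamma_{n+1}-\gamma_n|\le\beta_n$.*

*(d) Let $x$ lie in the pullback of $U_{n+1}(a)$ by $g_n^{q-1}$ which contains the critical value, and let $|y-\gamma_n(x)|\le\beta_n$. Then $H^{(q-1)q_n}(x,y)$ is within $\beta_{n+1}$ of the graph of $\gamma_{n+1}$.*

**Proof.** Take $a_0\le\beta^{10}$. We first construct graphs $\gamma_n$ which depend on both $c$ and $a$. Let $G_n(x)$ be the first coordinate of $H^{q_n}(x,\gamma_n(x))$, and let $\hat G_n$ be its affine normalization. The construction continues as long as $\hat G_n$ stays near $g_*$. We maintain the following property:

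> $(*)$ $H^{q_n}$ maps points within $\beta_n$ of the graph of $\gamma_n$ to within $a_0^{q_n}$ of that graph.

The graph of $\gamma_0$ is the image under $H^{q_0-1}$ of a disk in $\{y=0\}$ around $c_0$. The graph of $\gamma_{n+1}$ is the image under $H^{(q-1)q_n}$ of a part of the graph of $\gamma_n$. We take the part around the critical value which $G_n^{q-1}$ maps univalently onto a neighborhood of the range of the next renormalization.

Consider the vertical translates $y=\gamma_n(x)+t$, $|t|\le\beta_n$, of that part. On them, the first coordinate $x'$ of $H^{(q-1)q_n}$ is very close to $G_n^{q-1}$. So their images are graphs, and $|\partial x'/\partial x|\ge1/C$. At fixed $x'$, the Jacobian formula gives
$$\frac{\partial y'}{\partial t}=\frac{b^{(q-1)q_n}}{\partial x'/\partial x}.$$
Hence all these graphs lie within $a_0^{q_{n+1}}$ of the graph of $\gamma_{n+1}$. This proves (d).

By $(*)$, $|\gamma_{n+1}-\gamma_n|\le a_0^{q_n}$. Writing $H^{q_{n+1}}=H^{(q-1)q_n}\circ H^{q_n}$, we obtain $(*)$ at level $n+1$. The same Jacobian formula gives $(*)$ at level $0$. We also get
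$$\hat G_{n+1}=\mathcal R\hat G_n+O(a_0^{q_n/2}).\tag{8.1}$$

We now choose the parameter. Put $r_n=a_0^{q_n/8}$ and $T_n=T(\hat G_n)$. We claim that there is a holomorphic function $c^{(n)}(a)$ with the following properties:

- $\hat G_n$ is defined and near $g_*$ for $|c-c^{(n)}|\le r_n$;
- at $c=c^{(n)}$ we have $T_n=0$ and $|\partial_cT_n|\ge C^{-n-1}$.

For $n=0$ this follows from transversality. By (8.1), $T_{n+1}=\chi T_n+O(a_0^{q_n/2})$. Cauchy's estimates and Rouché's theorem give a simple zero $c^{(n+1)}$ within $a_0^{q_n/3}$ of $c^{(n)}$, with the required derivative. On the disk of radius $r_{n+1}$ about this zero, $\hat G_n$ is within $a_0^{q_n/5}$ of its value at $c^{(n)}$. That value lies in the hybrid class, where $\mathcal R$ contracts. So $\hat G_{n+1}$ is again near $g_*$, and the claim follows.

Put $c(a)=\lim c^{(n)}(a)$. Take $\gamma_n$ at $c=c(a)$, and let $g_n$ be $G_n$ at $c=c^{(n)}(a)$. The estimates above give (a)–(d). ∎

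Julia sets move holomorphically over the hybrid class. So there are holomorphic motions $h_n:J_n\to J(g_n)$ which conjugate $f_n$ to $g_n$. After dividing $a_0$ by $3$, they are uniformly bi-Hölder. The motion is a Lipschitz function of the map in the hybrid class, so (c) gives $|h_{n+1}-h_n|\le C^{n+1}\beta_n$ on $J_{n+1}$. Put $\Gamma_n(x)=(h_n(x),\gamma_n(h_n(x)))$. Then
$$|\Gamma_{n+1}-\Gamma_n|\le\beta_n^{3/4}\ \text{ on }J_{n+1},\qquad|H^{q_n}\circ\Gamma_n-\Gamma_n\circ f_n|\le\beta_n^{3/4}\ \text{ on }J_n.\tag{8.2}$$

**Lemma 8.2.** *Let $x\in J_n$, $|z-\Gamma_n(x)|\le\beta_n^{1/3}$ and $0\le k\le q_{n+1}$. If $p^k(x)\in J_i$ for some $i\le n$, then $|H^k(z)-\Gamma_i(p^k(x))|\le\beta_i^{1/4}$.*

**Proof.** Split the $k$ steps into at most $q$ returns at each of the levels $n,n-1,\dots,i$, in this order. By (8.2), an error $\beta_l^{1/3}$ at the start of level $l$ grows to at most $10^{q_{l+1}}(\beta_l^{1/3}+q\beta_l^{3/4})\le\beta_l^{1/4}$. At the start of the next level it is at most $\beta_l^{1/4}+\beta_{l-1}^{3/4}\le\beta_{l-1}^{1/3}$. ∎

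We also need the derivative of a return. At a point within $\beta_n^{1/4}$ of $\Gamma_n(x)$, write a tangent vector as $(u,\gamma_n'u+\upsilon)$. By (b) and Cauchy's estimates, its image under $DH^{q_n}$ has coordinates
$$u'=g_n'(h_n(x))\,u+O\big(\beta_n^{1/5}|u|+\|DH^{q_n}\||\upsilon|\big),\qquad|\upsilon'|\le\beta_n^{1/5}(|u|+|\upsilon|).\tag{8.3}$$
By (c), $|\gamma_n'-\gamma_i'|\le\beta_i^{1/2}$ at such a point for $i<n$.

## 9. The critical orbit and the motion of $E$

Let $(x_k^*)_{k\in\mathbb Z}$ be the orbit of $0$ in $\mathcal P$. By Lemma 8.2, the limits
$$z_k^0=\lim_{n\to\infty}H^{k+q_n}\big(\Gamma_n(x^*_{-q_n})\big)$$
exist and are holomorphic in $a$. They form a bounded orbit, and
$$|z_k^0-\Gamma_n(x_k^*)|\le\beta_n^{1/4}\quad\text{whenever }q_n\text{ divides }k.\tag{9.1}$$
This defines the line $L'$ and the critical value $v$.

**Proposition 9.1.** *Condition (A2) holds, with a constant $A$ independent of $\beta$.*

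**Proof.** Let $e\in E$ and $e_k=p^k(e)$. Put $t_0=q_0-1$, and $t_n=k_n+q_n$ for $n\ge1$. We construct an orbit starting on $L'$ such that
$$|z_k-\Gamma_n(e_k)|\le\beta_n^{1/4}\quad\text{whenever }k\ge t_n\text{ and }e_k\in J_n.\tag{9.2}$$
For $e=c_0$ we take the orbit of $z_1^0$, which satisfies (9.2) by (9.1).

*Existence.* Between $t_n$ and $t_{n+1}$, the orbit of $e$ makes at most $C^{n+1}$ returns $f_n$. By Proposition 7.1, the derivative along any block of these returns lies between $C^{-n-1}$ and $C^{n+1}$.

The same holds for $g_n$ along the points $h_n(e_k)$, with a larger $C$. To see this, choose a second point of $J_n$ at distance $C_3^{-n-1}$ from $e_{t_n}$, where $C_3$ is large. For both $f_n$ and $g_n$, derivatives are then comparable to ratios of distances between the two orbits. These distances are related by the bi-Hölder map $h_n$.

Call a curve an *$n$-graph* if it is a graph over $\mathbb D(h_n(e_{t_n}),\beta_n^{1/2})$ and lies within $\beta_n$ of the graph of $\gamma_n$. The curve $H^{t_0}(L')$ contains a $0$-graph.

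By Proposition 8.1(b) and the derivative bounds, the successive images of an $n$-graph under $H^{q_n}$ stay within $\beta_n$ of the graph of $\gamma_n$. Their first coordinates stay within $\beta_n^{3/4}$ of the corresponding iterates of $g_n$. So at time $t_{n+1}$ the image contains a graph over the next, much smaller, disk. It is an $(n+1)$-graph, by Proposition 8.1(d) applied at time $k_{n+1}+q_n\ge t_n$.

We obtain nested disks in $L'$ which shrink to a point $h_a(e)$. This point is the uniform limit of the preimages of the centers. So it is holomorphic in $a$, and $h_0(e)=e$. Its orbit is bounded, and Lemma 8.2 gives (9.2).

*Regularity.* Follow the vector $\partial_x$. At time $t_0$ it is almost tangent to $\gamma_0$. By (9.2) and (8.3), it stays almost tangent to $\gamma_n$ at the returns between $t_n$ and $t_{n+1}$. Up to a bounded factor, its first coordinate is multiplied by the derivatives of $g_n$. So it has norm at least $C^{-(n+1)^2}$ at those returns, and at least $10^{-q_n}C^{-(n+1)^2}$ in between. Since $k\ge q_n-1$ at these times, this is at least $A^{-k}$ for a suitable $A$. The finitely many times $k<t_0$ are covered by increasing $A$.

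*Injectivity.* Let $e\ne e'$ be points of $E$. For $k\ge t_0$, let $n=n(k)$ be the largest level with $\max(t_n,t'_n)\le k$. Put $\delta_n=10^{-C_4q_n}$, where $C_4$ is large. For one of the two orbits we have $k<t_{n+1}$. By Proposition 7.1, $k\le C^{n+1}$, and for that orbit both the distance to $0$ and the derivative at time $k$ are at least $C^{-n-1}$.

Suppose that $|e_k-e'_k|\le\delta_{n(k)}$ for all $k\ge t_0$. Then $\sum|e_k-e'_k|/|e_k|$ is small. So $|e_k-e_k'|/|e-e'|$ is comparable to both derivatives, and is at least $C^{-n(k)-1}$. This is impossible for large $k$.

Let $k$ be the first time at which the inequality fails, and put $n=n(k)$. As $E$ is small, $k>t_0$. The components of the cycle of $J_n$ are at least $10^{-q_n}C^{-n-1}$ apart. So at time $k-1$ the two orbits lie in the same component. There is therefore a time $k'\in(k-q_n,k]$, with $k'\ge\max(t_n,t_n')$, at which both lie in $J_n$.

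At that time they are at least $10^{-q_n}\delta_n$ apart. Their images under $\Gamma_n$ are then more than $2\beta_n^{1/4}$ apart. By (9.2), $h_a(e)\ne h_a(e')$. ∎

**Proposition 9.2.** *Condition (A1) holds.*

**Proof.** Start at time $-q_n$ with the vector $(1,\gamma_n')$, and carry it along the orbit $z^0$. The derivatives of $g_l$ at the points $h_l(x^*_{-jq_l})$, $1\le j\le q$, are bounded above and below. By (8.3) and descending induction on $l$, the vector satisfies $|\upsilon|\le\beta_l^{1/6}|u|$ at the times $-q_l$ and $0$, and $|u_{-q_l}|\asymp|u_0|$. Normalize it by $u_0=1$.

*The upper bound.* Let $k\le q_l$. Go from time $-q_l$ to time $-k$ by at most $q$ returns at each level, in descending order, followed by fewer than $q_0$ steps. By (8.3), each return multiplies the largest norm attained so far by at most $C$. Thus $|w_{-k}|\le C^{l+1}$.

By Montel's theorem, a subsequence of these vectors converges as $n\to\infty$. The limit $w^0$ is holomorphic in $a$ and satisfies the polynomial upper bound in (A1).

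*The lower bound.* Let $B_n$ be the supremum of $\|DH^k(z^0_j)\|$ over $0\le k\le q_n$ with $q_n\mid j+k$. A segment counted in $B_{n+1}$ consists of a segment counted in $B_n$, followed by fewer than $q$ returns of level $n$.

After the first piece, the image of a unit vector has $|u|\le B_n$ and $|\upsilon|\le C$. Indeed, if the length of that piece lies between $q_i$ and $q_{i+1}$, it ends with a return of level $i$. Then $|\upsilon|\le C\,10^{q_{i+1}}\beta_i^{1/5}$. Pieces shorter than $q_0$ have bounded norm.

Now (8.3) gives $B_{n+1}\le CB_n$. So $|w^0_{-k}|\ge1/B_n\ge C^{-n-1}$ for $k\le q_n$. This is the polynomial lower bound.

*Forward contraction.* The point $h_n(0)$ is critical for $g_n$. So (8.3) gives $|w^0_{q_n}|\le\beta_n^{1/7}$. By Proposition 9.1, the point $z_1^0$ is regular for all time, with a constant $A$ independent of $\beta$. Passing to the limit in Lemma 3.1(b) gives an almost vertical unit vector $\hat w$ at $z^0_1$ with $|\hat w_k|\le\Lambda^{k+1}|b|^k$ for all $k$.

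Write $w_1^0=\alpha\partial_x+\alpha'\hat w$. For small $\beta$, the bound on $|w^0_{q_n}|$ forces $\alpha=0$. The second coordinate of $w^0_1$ is $a$, so $|\alpha'|\le2|a|$. Therefore $|u^0_k|\le2\Lambda^{k+1}|b|^k$. Increasing $A$ gives (A1). ∎

**Proof of Theorem 1.3.** The curve is given by Proposition 8.1, and the set $E$ by Proposition 7.1. Propositions 9.1 and 9.2 show that the curve is admissible. ∎

## 10. Conclusions

Connectivity of the Julia set of a Hénon map does not force an attracting or a neutral cycle. In our examples the role of a basin is played by a nowhere dense set of bounded orbits with a very thin complement.

We have not proved that $K^+$ has empty interior for these maps. By the classification of Lyubich and Peters [LP1], a component of the interior would have to be wandering or the basin of a Herman ring. We expect that neither occurs.

Theorem 1.2 uses no renormalization, and it may apply to other curves. The natural candidates are the curves $\mathcal P_\lambda$ of [RT] with $\lambda=e^{2\pi i\theta}$ and $\theta$ irrational of bounded type. We have not verified that they are admissible. If they are, then $J$ is connected for most small $a$ on them, although for the golden mean it is disconnected for a dense set of $a$ by [YY].
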